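\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist{nosep,topsep=1ex}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\Of}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\ord}{ord}

\title{Approximating Longest Increasing and Common Subsequences\\ in Subpolynomial Space and Update Time}
\author{Claude}
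\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The length of the longest increasing subsequence (LIS) of a stream of $n$ integers can be approximated within a factor $1-\eps$ in $\widetilde O(\sqrt n)$ space (Gopalan, Jayram, Krauthgamer, Kumar; 2007). This is optimal for deterministic algorithms (G\'al, Gopalan; 2007, and Erg\"un, Jowhari; 2008). Whether randomization helps, even for a constant-factor approximation, is a long-standing question in streaming.

We show that subpolynomial space suffices. For all constants $\eps,\delta>0$, a randomized one-pass algorithm maintains a $(1-\eps)$-approximation of the LIS length using $O(n^\delta)$ space and $O(n^\delta)$ worst-case time per element. The same bounds hold for the longest common subsequence (LCS) of the stream and a fixed string that supports next-occurrence queries, over any alphabet. In particular, the space needed to approximate LCS in the asymmetric streaming model drops from $\widetilde O(\sqrt n)$ to $O(n^\delta)$.

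Our algorithm is an online precision sampling tree. Each node estimates an optimal path, rather than a sum, from a small sample of its children. It decides where to evaluate a child using only the part of the stream that it has already read.
\end{abstract}

\section{Introduction}
Many sequences arrive one symbol at a time or keep being edited, and their similarity has to be kept current at a small cost per change. Kociumaka, Mukherjee, and Saha~\cite{KMS23} showed that this cost can be subpolynomial for edit distance. By maintaining the precision sampling tree of Andoni, Krauthgamer, and Onak~\cite{AKO10}, they obtained an $n^{o(1)}$-approximation with $n^{o(1)}$ update time. It is natural to ask how far sampling trees can go. Can the factor be arbitrarily close to one? Can they handle the \emph{longest common subsequence} (LCS), about which an approximate edit distance says nothing when the strings are far apart? Can the \emph{memory} be subpolynomial too?

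In this paper, we study these questions when symbols are appended to one string and the other string is fixed. If the fixed string is $0,1,\dots,n-1$, this is the problem of estimating the \emph{longest increasing subsequence} (LIS) of a stream. Gopalan, Jayram, Krauthgamer, and Kumar~\cite{GJKK07} proved that the exact length requires linear space, and they gave a deterministic $(1-\eps)$-approximation in $\widetilde O(\sqrt{n/\eps})$ space. G\'al and Gopalan~\cite{GG07} and Erg\"un and Jowhari~\cite{EJ08} proved an $\Omega(\sqrt n)$ lower bound for deterministic algorithms, and Chakrabarti~\cite{Cha12} showed that their arguments fail against randomization. Deciding whether a randomized algorithm can achieve some constant factor in $o(\sqrt n)$ space has been repeatedly posed as a major open problem~\cite{SS13,ANSS22}. As G\'al, Kol, Saxena, and Yu~\cite{GKSY26} recently noted, the known randomized bounds are still $\Omega(\log n)$ and $\widetilde O(\sqrt n)$. For an arbitrary fixed string, known as the \emph{asymmetric streaming} model, the best bound is also $\widetilde O(\sqrt n)$~\cite{FHRS20,CJLZ20}.

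We show that randomization reduces both the space and the update time below every power of $n$. For a string $Y$, let $\nxt_Y(\sigma,y)$ be the least $y'>y$ with $Y[y'-1]=\sigma$, or $\infty$ if there is none.

\begin{theorem}\label{thm:main}
For all constants $\eps,\delta\in(0,1)$, there is a randomized algorithm that is given $n$ and an oracle for $\nxt_Y$, where $|Y|\le n$, and reads a string $X$ of length at most $n$ once from left to right. After each prefix $X'$, it reports a number $Z$ with
\[(1-\eps)\LCS(X',Y)\le Z\le\LCS(X',Y).\]
It uses $O(n^\delta)$ bits of memory and $O(n^\delta)$ worst-case time per symbol, counting an oracle call as one step. For every fixed $X$ and $Y$, all reports are correct with probability $1-n^{-\omega(1)}$.
\end{theorem}

\begin{corollary}\label{cor:main}
For all constants $\eps,\delta\in(0,1)$, with high probability, one can $(1-\eps)$-approximate:
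\begin{enumerate}[label=(\alph*)]
\item the LIS length of a stream of $n$ integers of magnitude $n^{O(1)}$, in one pass, with $O(n^\delta)$ space and $O(n^\delta)$ time per element;
\item the LCS length in the asymmetric streaming model, in one pass and $O(n^\delta)$ space;
\item the LCS length of two stored strings over an integer alphabet, in $O(n^{1+\delta})$ time;
\item the LCS length $L$ of two strings subject to arbitrary edits, in $O(n^\delta(1+\frac m{L+1}))$ amortized time per edit, where $m$ is the length of the shorter string.
\end{enumerate}
\end{corollary}

The constants are very large functions of $\eps$ and $\delta$, and only the length is estimated. We leave open whether polylogarithmic space suffices in (a) and whether the factor $m/(L+1)$ can be removed from (d).

The proof has two main components. The first extends precision sampling from sums to optimal paths in an arbitrary acyclic graph. The second is an online rule for choosing the positions of $Y$ at which a block of $X$ is evaluated. It keeps the number of simultaneous evaluations small however the common subsequence is spread over $Y$.

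\subsection{Related Work}
Saks and Seshadhri~\cite{SS13} estimate the LIS length of a stream in polylogarithmic space, but with additive error $\eps n$. Nimavat~\cite{Nim23} gives a randomized $\alpha$-approximation in $\widetilde O(\sqrt n/\alpha)$ space. With random access, LIS can be estimated in sublinear time~\cite{SS17,ANSS22}, and with near-linear memory it can be approximated under arbitrary updates~\cite{KS21,GJ21}. For stored strings, Nosatzki~\cite{Nos21} approximates LCS within a factor $n^{o(1)}$ in linear time, and Mao and Rubinstein~\cite{MR26} achieve $1-\eps$ in $n^2/2^{\log^{\Omega(1)}n}$ time.

The closest work in technique is the almost-linear-time approximation scheme for edit distance in~\cite{OAI26}. It also keeps a sequence of improving tables, predicts a good decomposition from earlier tables by an entropy-regularized rule, and pays for unsampled work by decreasing a table index. Like~\cite{MR26}, it relies on regularity properties of alignments, which arbitrary graphs lack. Our prediction rule combines entropy regularization over a polytope~\cite{KWK10} with the Prod update~\cite{CMS07}. We choose representatives by random ranks as in~\cite{Coh97}, and the contexts in Section~\ref{sec:probe} are a hierarchical form of the sparsified patience-sorting table of~\cite{GJKK07}. Sampling layers of a graph of constant width goes back to Newman~\cite{New02}.

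\section{Preliminaries}
\paragraph{Notation.}
We write $[i\dd j)=\{i,\dots,j-1\}$ and $[i\dd j]=\{i,\dots,j\}$, and $\log$ is binary. The parameters $\eps,\delta,\gamma,\eta$ are rational constants. Hidden constants may depend on them, but \emph{exponents in $\poly(\cdot)$ are absolute}. Sizes are assumed to exceed a sufficiently large constant. \emph{With high probability} (w.h.p.) means that the failure probability is smaller than every inverse polynomial, so polynomial union bounds are left implicit. By Bernstein's inequality, a sum $W$ of independent $[0,1]$-valued variables with mean $\mu$ satisfies
\begin{equation}\label{eq:chernoff}
\Pr[|W-\mu|>\delta\mu+\lambda]\le2\exp(-\delta\lambda/3)\qquad(0<\delta\le1,\ \lambda>0).
\end{equation}

\paragraph{Anchors.}
Let $\ord(c)$ be the exponent of the largest power of two dividing $c$. The \emph{anchor} of a nonempty interval of positive integers is its unique element $a$ maximizing $\ord(a)$. The interval lies in the \emph{range} $(a-2^{\ord(a)},a+2^{\ord(a)})$ of $a$. Ranges of equal order are disjoint. Thus, each $c$ lies in the ranges of at most $\log N+1$ elements of $[1\dd N]$, which we call the anchors \emph{above} $c$.

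\paragraph{Path Sampling.}
A \emph{column graph} of size $N$ is a directed acyclic graph with at most $N$ vertices and $N$ edges. Its vertices have positions $\pos(z)\in[1\dd N]$ that do not decrease along edges. Some edges $(z,z')$ are \emph{items}, and each item has a \emph{column} in $[\pos(z)\dd\pos(z'))$. An unknown set of items is \emph{marked}, and $\opt$ is the largest number of marked items on a path.

A \emph{sampling algorithm with rate $\rho$} first draws a set $S$ of columns with $\Pr[c\in S]\le\rho$ for every $c$. The distribution of $S$ depends only on the numerical parameters, not on the graph. The algorithm then sees the graph and learns which items with columns in $S$ are marked.

\begin{theorem}[Path Sampling]\label{thm:path}
For all constants $\eps,\delta>0$, there is a sampling algorithm that, given $N$ and $t\ge1$, has rate $O(N^\delta/t)$, runs in $\poly(N)$ time, and w.h.p.\ returns $Z\ge0$ with $(1-\eps)\opt-t\le Z\le\opt$.
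\end{theorem}

We will apply this to positions in $Y$, of which there are too many to use as vertices. The next corollary, proved in Appendix~\ref{app:chain}, removes this difficulty. An \emph{offer} is an interval $[l,r]$ with integers $0\le l<r\le n$, together with a positive value. Suppose that offers are assigned to \emph{slots}. A \emph{chain} is a sequence of offers from strictly increasing slots, each ending no later than the next begins. Let $F(l,r)$ be the largest total value of a chain within $[l,r]$.

Fix an integer $g=\Theta(n^\gamma)$. A \emph{window} of level $h$ is an interval $[ig^h,(i+1)g^h]$. For $h\ge1$, its \emph{grid points} are the multiples of $g^{h-1}$ in it. For a set $\Of$ of offers, $U(\Of)$ consists of their endpoints and the grid points of all windows of level at most $\lceil\log_gn\rceil$ that contain an offer of $\Of$. Note that $|U(\Of)|=O(g|\Of|)$.

\begin{corollary}[Chain Sampling]\label{cor:chain}
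Fix constants $\eta,\delta,\gamma>0$, and let $s>0$. Consider $a\le g$ slots, each with $O(\log n)$ lists of offers. Every list has a \emph{scale} $s'\le s$ that bounds the values of its offers. Knowing only the scales, one can sample a set of lists that includes each list of scale $s'$ with probability $O(g^\delta s'/s)$. From the set $\Of$ of offers in the sampled lists, one can compute a list $\Of'$ with $U(\Of')\subseteq U(\Of)$ and at most one offer per interval such that, w.h.p.,
\begin{enumerate}[label=(\alph*)]
\item every offer $[l,r]$ in $\Of'$ has value at most $F(l,r)$;
\item for all $l<r$, the largest value of an offer of $\Of'$ within $[l,r]$, or $0$ if there is none, is at least $(1-\eta)F(l,r)-\eta s$.
\end{enumerate}
The running time is $\poly(g,|\Of|)$.
\end{corollary}

\section{Technical Overview}
\subsection{Step 0: Path Sampling with a Polylogarithmic Factor (Section~\ref{sec:weak})}
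Split a path with $b^k$ marked items recursively into $b$ parts, where $b$ is polylogarithmic. We would like to evaluate only a few parts at each level. However, there are exponentially many ways to split, and the one that looks best on a sample may be poor. We therefore keep $J=O(\delta k)$ tables of increasing quality at every level. Table $j$ reads table $j$ of the level below only on a sample, but it reads the earlier tables in full. The index can drop at most $J$ times, so the full reads cost only a factor $b^J=N^{O(\delta)}$.

The earlier tables determine a list of fractional decompositions that is short enough to be tested on the sample. Whenever the list misses the gain of an optimal decomposition, an entropy potential decreases. We express the resulting inequalities through a token that starts with index $J$ and descends the levels. An adversary with a budget of $O(\log k)$ per level pushes its index down. The token ends with a positive index with probability $k^{-O(1)}$, which gives a polylogarithmic factor.

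\subsection{Step 1: Path Sampling with Factor $1-\eps$ (Section~\ref{sec:strong})}
Step 0 works for every graph. In particular, it works for the graph that describes $\ell$ consecutive levels of our own algorithm together with a counter for the value already known. This lets the token skip $\ell$ levels unharmed with probability $\ell^{-O(1)}$. The adversary thus gains little by concentrating its budget, while spreading the budget gives the token many chances to escape. Each time we square $\ell$, the effective budget shrinks by a constant factor. After constantly many squarings, the token survives with probability $1-o(1)$.

\subsection{Step 2: Choosing the Starting Positions Online (Section~\ref{sec:probe})}
A \emph{probe} asks how far one has to advance in $Y$ from a given position to match a given number of symbols from an interval of $X$. We reduce a probe to probes on $g$ sub-blocks. Sampling saves a factor of almost $g$, so each sub-block may have only slightly more than $g$ candidate starting positions. The exact dynamic program would supply such candidates, but computing it requires all sub-blocks.

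Instead, we work in a constant number of rounds. In each round, we approximate the dynamic program on the current candidates and subdivide the gaps between candidates into which its thresholds fall. Either the round is already accurate, or it shrinks the gaps around a constant fraction of an optimal solution by a polynomial factor. The latter can happen only constantly often. Thresholds depend only on earlier sub-blocks, so all rounds run in the same pass.

\subsection{Step 3: Bounding the Memory (Section~\ref{sec:full})}
We apply Step 2 recursively to constant depth, giving every probe its own random bits. At any point of the stream, the open probes form a branching process with mean offspring $O(g^\delta)$. A single probe may open $\poly(g)$ others at once, but independence prevents these bursts from multiplying across levels.

\section{Path Sampling with a Polylogarithmic Factor}\label{sec:weak}
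In this section and the next, we assume $\delta<1/10$ and design an algorithm for a given \emph{target} $t$. It has rate $N^{O(\delta)}/t$, its output is at most $\opt$, and its output is large compared with $t$ whenever $\opt\ge t$. Taking the maximum over the targets $\lceil t(1+\eps)^i\rceil\le N$ and rescaling $\eps,\delta$ then gives guarantees of the form in Theorem~\ref{thm:path}. If $t\le N^\delta$, we read all columns, so assume $t>N^\delta$.

Write $u\preceq v$ if $v$ is reachable from $u$. A \emph{piece} is a pair $e=(u,v)$ with $u\preceq v$ and $\pos(u)<\pos(v)$. Its anchor is that of $[\pos(u)\dd\pos(v))$, and $\ord(e)$ is the order of this anchor. A \emph{$T$-decomposition} of a pair $u\preceq v$ is a possibly empty sequence of $q\le T$ pieces $(u_i,v_i)$ with
\[u\preceq u_1\preceq v_1\preceq\dots\preceq u_q\preceq v_q\preceq v.\]
These pieces have distinct anchors. A \emph{table} $x$ assigns to each piece a value in $[0,1]\cap\tau\mathbb Z$, where $1/\tau$ is an integer. For a decomposition $\pi$, put $x(\pi)=\sum_{e\in\pi}x(e)$.

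\subsection{Recovery at One Level}
\begin{lemma}\label{lem:recover}
Let $(\log N)^{20/\delta}\le b\le1/\tau\le N$ and $J\le\log N$. Let $\Pi$ be the set of $b$-decompositions of a piece, and let $\E$ be a set of at most $M$ pieces, where $M\ge1$. Let $0=x_0\le\dots\le x_J$ be tables, and put $y_j=x_j-x_{j-1}$. Let $S$ contain each column independently with probability $\rho=b^{\delta-1}$.

A number $Z_j$ can be computed in $\poly(N,(b/\tau)^J)$ time from $x_0,\dots,x_{j-1}$ and the values of $x_j$ on pieces anchored in $S$, with the following guarantee. For every fixed $\pi\in\Pi$, w.h.p., all $j\in[1\dd J]$ satisfy
\[x_{j-1}(\pi)+(1-6\delta)\sum_{e\in\pi\cap\E}\exp(-\beta_j(e))\,y_j(e)-2\tau b\ \le\ Z_j\ \le\ \max_{\pi'\in\Pi}x_j(\pi').\]
Here $\beta_j(e)\ge0$ and $\sum_{j,e}\beta_j(e)\le C_\delta b(1+\ln M)$, where $C_\delta$ depends only on $\delta$.
\end{lemma}
\begin{proof}
Put $L=b^{\delta/4}$ and $K=b^{1-\delta/2}$. Let $\Lambda$ consist of the numbers $(1+\delta)^i/b$, $i\ge0$, up to the first one that is at least $1/\tau$. Define $w_{j,\lambda}(e)=\min(\lambda y_j(e),L)$ for $e\in\E$, and $w_{j,\lambda}(e)=0$ otherwise. Identify decompositions with their indicator vectors.

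\emph{Algorithm.} A \emph{hint} for index $j$ is a sequence $(v_i,\lambda_i)_{1\le i<j}$ with $v_i\in[0,b]\cap\tau\mathbb Z$ and $\lambda_i\in\Lambda\cup\{0\}$; put $v_0=0$. It defines
\begin{align*}
P&=\{p\in\operatorname{conv}\Pi:\ip p{x_i}\ge v_i\text{ for all }i<j\},\\
\Phi(p)&=\sum_{e\in\E}p(e)\Big(1-\ln(Mp(e))+\sum_{1\le i<j}\ln(1+w_{i,\lambda_i}(e))\Big).
\end{align*}
Suppose that $P\ne\emptyset$, and let $p^*$ maximize the concave function $\Phi$ on $P$. First-order optimality gives
\begin{equation}\label{eq:kl}
\Phi(p)\le\Phi(p^*)-\sum_{e\in\E}\Big(p(e)\ln\frac{p(e)}{p^*(e)}-p(e)+p^*(e)\Big)\qquad(p\in P).
\end{equation}
(If $p^*(e)=0$ for some $e\in\E$, then $p(e)=0$ throughout $P$, since the slope at zero is infinite.) Each summand is at least $(\sqrt{p(e)}-\sqrt{p^*(e)})^2$. By Cauchy--Schwarz, any $\tilde p\in P$ with $\Phi(\tilde p)\ge\Phi(p^*)-\frac1{4b}$ has $\sum_{e\in\E}|\tilde p(e)-p^*(e)|\le1$. We find such a $\tilde p$ by linear programming with a piecewise linear approximation of $\Phi$. This is possible because $\operatorname{conv}\Pi$ is a projection of the flow polytope of an acyclic graph of size $\poly(N)$.

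For every feasible hint and every $\lambda\in\Lambda$, let $\hat A$ be $1/\rho$ times the sum of $\tilde p(e)w_{j,\lambda}(e)$ over pieces anchored in $S$. Form the candidate
\begin{equation}\label{eq:cand}
v_{j-1}+\frac{\hat A-\delta K/4}{(1+\delta)\lambda}.
\end{equation}
One more \emph{direct} candidate is the largest weight of a decomposition when pieces anchored in $S$ weigh $x_j$ and the others weigh $x_{j-1}$. Let $Z_j$ be the largest candidate.

\emph{Upper bound.} Each column contributes at most $L$ to $A=\ip{\tilde p}{w_{j,\lambda}}$. There are $\exp(O(\log^2N))$ candidates, and $L\log^3N/\rho\le\delta K/4$. By~\eqref{eq:chernoff}, w.h.p.\ they all satisfy $|\hat A-A|\le\delta A+\delta K/4$. Then \eqref{eq:cand} is at most $v_{j-1}+A/\lambda\le\ip{\tilde p}{x_j}$. The direct candidate also obeys the upper bound.

\emph{The right hints.} We extend one hint for $j=1,\dots,J$. Let $\Phi_j$ and $p_j$ be its objective and maximizer at index $j$. Put
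\[Q(\lambda)=\sum_{e\in\pi}\frac{w_{j,\lambda}(e)}{1+w_{j,\lambda}(e)}.\]
Let $\lambda^*$ be the largest $\lambda\in\Lambda$ with $Q(\lambda)\le K$ or $\ip{p_j}{w_{j,\lambda}}\le Q(\lambda)$. It exists because $Q(1/b)\le1$. Set $v_j=x_j(\pi)$, so that $\pi$ stays feasible. Set $\lambda_j=\lambda^*$ if $Q(\lambda^*)>K$, and $\lambda_j=0$ otherwise.

Write $w=w_{j,\lambda^*}$, $\varphi(z)=\ln(1+z)-\frac z{1+z}$, and $G_j=\sum_{e\in\pi}\varphi(w(e))$. The potential $\Psi_j=\Phi_j(p_j)-\Phi_j(\pi)$ is nonnegative, and $\Psi_1\le1+b\ln M$. If $\lambda_j=0$, then $\Psi_{j+1}\le\Psi_j$ and $G_j\le(1+\ln(1+L))K$; these $G_j$ sum to at most $b$. Otherwise, combine \eqref{eq:kl} with the inequality $p\ln(1+z)-(p\ln\frac pq-p+q)\le qz$ to get $\Phi_{j+1}(p_{j+1})\le\Phi_j(p_j)+\ip{p_j}w$. Since $\ip{p_j}w\le Q(\lambda^*)$, this gives $\Psi_{j+1}\le\Psi_j-G_j$. Consequently,
\begin{equation}\label{eq:gain}
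\textstyle\sum_jG_j\le1+b+b\ln M.
\end{equation}

\emph{Lower bound.} We claim that
\begin{equation}\label{eq:first}
Z_j\ge x_{j-1}(\pi)+(1-4\delta)Q(\lambda^*)/\lambda^*-\tau b.
\end{equation}
If $\lambda^*\ge1/\tau$, the direct candidate suffices. Otherwise, $\lambda=(1+\delta)\lambda^*$ satisfies $\ip{p_j}{w_{j,\lambda}}>Q(\lambda)>K$. Its candidate has $A\ge Q(\lambda)-L$, and hence $\hat A-\delta K/4\ge(1-2\delta)Q(\lambda)$. As $Q(\lambda)\ge Q(\lambda^*)$, this proves~\eqref{eq:first}.

Call the $\lceil K\rceil$ pieces of $\pi\cap\E$ with largest $y_j$ \emph{top} (all of them if there are fewer). If some piece is not top, then w.h.p.\ a top piece is anchored in $S$. The direct candidate thus gives
\begin{equation}\label{eq:second}
Z_j\ge x_{j-1}(\pi)+\max(\{0\}\cup\{y_j(e):e\in\pi\cap\E\text{ is not top}\}).
\end{equation}
Average \eqref{eq:first} and \eqref{eq:second} with weights $1-\delta$ and $\delta$, and define $\beta_j$ as follows.
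\begin{itemize}
\item For top pieces, $\beta_j(e)=\ln(1/\tau)$. Their terms in the claimed bound sum to at most $\tau b$.
\item For other pieces with $w(e)=L$, put $\beta_j(e)=\ln(b/\delta)=O(\varphi(L)/\delta)$. Their terms are covered by $\delta$ times the maximum in~\eqref{eq:second}.
\item For the remaining pieces, $\beta_j(e)=\varphi(w(e))/\delta$. Each contributes $y_j(e)/(1+w(e))$ to $Q(\lambda^*)/\lambda^*$, and $\frac1{1+z}\ge(1-\delta)\exp(-\varphi(z)/\delta)$. The last inequality holds because $\varphi$ is a nonnegative convex function of $\ln(1+z)$ with slope $\delta$ at $-\ln(1-\delta)$.
\end{itemize}
This gives the lower bound. The top pieces contribute at most $J\lceil K\rceil\ln N\le b$ to $\sum\beta_j(e)$, and \eqref{eq:gain} bounds the rest.
\end{proof}

\subsection{Algorithm}
\paragraph{Fixing the Parameters.}
Choose an integer $k=(1-o(1))\frac{\delta\log t}{21\log\log N}$, and let $b$ be the largest integer with $b^k+b^{k-1}\le t$. Then $b=(\log N)^{(21+o(1))/\delta}$ and $b^k=(1-o(1))t$. Set
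\[J=\lfloor10\delta k\rfloor+1,\qquad H=\Big\lceil\frac{10\log N}{\eps\delta k}\Big\rceil=O(\log k).\]
The value $\tau$ will be $b^{-c}$ for an integer constant $c\ge1$.

Order the vertices uniformly at random. For a piece $e=(u,v)$, let $V(e)=\{z:u\preceq z\preceq v\}$. Let $\E_h(e)$ consist of the pieces $e'$ that have both endpoints among the first $2^h$ vertices of $V(e)$ and satisfy $\ord(e')\ge\ord(e)-h$. Thus $|\E_h(e)|\le4^h$.

\paragraph{Tables.}
We define tables $x_{i,j}$ for levels $i\in[0\dd k]$ and indices $j\le J$. They vanish for $j\le0$. For $j\ge1$, the value $x_{0,j}(u,v)$ is $1$ if a marked item leads from $u$ to $v$, and $0$ otherwise. Each level $i\ge1$ has an independent sample $S_i$, shared by all pieces and indices. For a piece $e$, apply Lemma~\ref{lem:recover} to the tables of level $i-1$ with $\E=\E_H(e)$. Let $x_{i,j}(e)$ be the maximum of $x_{i,j-1}(e)$ and $Z_j/b$, capped at $1$ and rounded down to a multiple of $\tau$. The output is $b^k\max_ex_{k,J}(e)$.

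The tables below level $i$ are independent of $S_i$. By induction, w.h.p., some $u$--$v$ path has at least $b^ix_{i,j}(u,v)$ marked items. Hence the output is at most $\opt$.

\paragraph{Rate.}
The output depends on a mark in column $c$ only through nested pieces whose intervals contain $c$. At each level, the dependence either decreases the index or uses a piece anchored in $S_i$. So it suffices to read $c$ if at least $k-J$ of the sets $S_i$ contain an anchor above $c$. The probability of this is at most
\begin{equation}\label{eq:rate}
2^k\big((\log N+1)b^{\delta-1}\big)^{k-J}\le N^{13\delta}/t.
\end{equation}
We compute all tables treating unread items as unmarked, which does not change the output. The analysis below refers to the tables defined by the true marks.

\subsection{Correctness}\label{sec:token}
In an ordered tree, call a child \emph{inner} if it is neither first nor last. Call a descendant inner if it is reached through inner children only.

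\begin{lemma}\label{lem:tree}
Suppose that $\opt\ge t$. W.h.p.\ over the vertex order, there is a complete $b$-ary tree of height $k$ with a piece $e(A)$ at each node $A$, and there are numbers $h_1(\omega),\dots,h_k(\omega)\ge0$ for each inner leaf $\omega$, such that:
\begin{enumerate}[label=(\alph*)]
\item the pieces at the leaves are marked items, and the pieces of the inner descendants $\ell$ levels below a node $A$ form a $b^\ell$-decomposition of $e(A)$;
\item $\sum_\omega\sum_ih_i(\omega)\le10b^k\log N$;
\item if $A_i$ is the ancestor of $\omega$ at height $i$ and $h_{i-\ell+1}(\omega)+\dots+h_i(\omega)\le\ell H$, then $e(A_{i-\ell})\in\E_{\ell H}(e(A_i))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a path with $t$ marked items. Skip the first $o\in[0\dd b^{k-1})$ of them and use the next $b^k$ as leaves. For a node $A$, let $V(A)$ be the set of vertices that lie, in the order $\preceq$, between the tail of its first item and the head of its last item. Put $f(A)=\log|V(A)|$. The \emph{pin} of $A$ is the first vertex of $V(A)$ in the random order. If $A$ has first child $A^-$ and last child $A^+$, then $e(A)$ is the pair of their pins. Property (a) follows, and $V(e(A))\subseteq V(A)$.

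With the convention $f(A_0^\pm)=0$, define
\[h_i=[f(A_i)-f(A_{i-1}^-)]+[f(A_i)-f(A_{i-1}^+)]+[\ord(e(A_i))-\ord(e(A_{i-1}))]+2\log\log N.\]
The first two brackets are nonnegative for all leaves, and each is at least $f(A_i)-f(A_{i-1})$. The third is nonnegative for inner leaves. W.h.p., for every descendant $A'$ of every node $A$, the pin of $A'$ is among the first $2^{f(A)-f(A')}\log^2N$ vertices of $V(A)$. Telescoping gives (c).

For (b), choose $o$ and a leaf uniformly at random. For $2\le i\le k$, the nodes $A_{i-2}$, $A_{i-1}^-$, and $A_{i-1}^+$ have the same size. The index of the first item of each has point probabilities at most $b^{-k}$, on a common set of $b^k+b^{k-1}$ values. These three distributions are therefore within total variation distance $1/b$ of each other. Hence, for each sign,
\[\mathbb E\sum_{i=1}^k[f(A_i)-f(A_{i-1}^\pm)]\le\mathbb Ef(A_1)+\mathbb E\sum_{i=2}^k[f(A_i)-f(A_{i-2})]+\tfrac kb\log N\le4\log N.\]
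Fix an $o$ for which the two sums together average at most $8\log N$; this choice does not involve the random order. The other two terms of $h_i$ each sum to at most $\log N$.
\end{proof}

\paragraph{The Token.}
For a node $A$ at height $i$, write $x_j(A)=x_{i,j}(e(A))$. Lemma~\ref{lem:recover}, applied to its inner children $A'$, gives w.h.p.
\begin{equation}\label{eq:step}
x_j(A)\ge\frac1b\sum_{A'}\big(r_j(A')x_j(A')+(1-r_j(A'))x_{j-1}(A')\big)-3\tau.
\end{equation}
Here $r_j(A')=(1-6\delta)\exp(-\beta_j(A'))$ if $e(A')\in\E_H(e(A))$, and $r_j(A')=0$ otherwise. We put $\beta_j=0$ wherever it is undefined; for $j\le0$, the inequality is trivial.

Fix the algorithm's randomness so that these inequalities hold. The randomness below is only a device of the analysis. For an inner leaf $\omega$, a token starts at the root with index $J$ and walks to $\omega$ in $k$ \emph{steps}. When it enters $A'$ with index $j$, it keeps the index with probability $r_j(A')$ and otherwise decreases it by one. It \emph{survives} if its final index is positive. Unrolling \eqref{eq:step} gives
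\begin{equation}\label{eq:survive}
x_J(\text{root})\ge b^{-k}\sum_{\omega\text{ inner}}\Pr[\text{the token for $\omega$ survives}]-3k\tau.
\end{equation}

By Markov's inequality, a $1-2\eps-o(1)$ fraction of the leaves are \emph{typical}: they are inner and satisfy
\[\sum_ih_i(\omega)\le\frac{10\log N}\eps,\qquad\sum_{i,j}\beta_j(A_i)\le Ck\ln k.\]
The constant $C$ depends only on $\eps$ and $\delta$, and in particular not on $\tau$. Fix a typical leaf.

For now, a \emph{block} is a single step. Section~\ref{sec:strong} adds longer blocks of consecutive steps, keeping the family laminar. A step is \emph{heavy} if it belongs to a block on which the average of $h_i(\omega)$ exceeds $H$. The maximal such blocks are disjoint, so at most $\delta k$ steps are heavy. Declare all heavy steps \emph{forced}, and force each other step independently with probability $6\delta$. With probability $1-o(1)$, at most $8\delta k$ steps are forced. Condition on such a set of forced steps.

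Let the token always lose one unit in a forced step, and keep its index in any other step with probability $\exp(-\beta_j)$. This can only decrease the survival probability: under the natural coupling, a token with a lower index never passes one with a higher index. Define the \emph{lag} as the total loss so far minus the number of forced steps passed. For a given step, the lag determines the index. Thus, there are numbers $\beta(s,a)\ge0$ with
\begin{equation}\label{eq:budget}
\sum_{s=1}^k\sum_{a\ge0}\beta(s,a)\le Ck\ln k
\end{equation}
such that, in step $s$, a lag of $a$ is kept with probability $\exp(-\beta(s,a))$ and otherwise grows by one. The token survives if its final lag is at most $2\delta k$.

\begin{proposition}\label{prop:weak}
For every constant $\delta>0$, there is a sampling algorithm with rate $O(N^\delta/t)$ and running time $N^{O_\delta(1)}$ that w.h.p.\ returns $Z\ge0$ with $\opt/(\log N)^{O_\delta(1)}-t\le Z\le\opt$.
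\end{proposition}
\begin{proof}
Take $\eps=1/10$. By \eqref{eq:budget}, some $a\le\delta k$ has $\sum_s\beta(s,a)\le(C/\delta)\ln k$. The lag never exceeds this $a$ with probability at least $k^{-C/\delta}$. So \eqref{eq:survive} is at least $\frac12k^{-C/\delta}-3k\tau$, which is at least $\frac14k^{-C/\delta}$ for $\tau=b^{-c}$ and a large constant $c$. The running time follows from $(b/\tau)^J=N^{O_\delta(1)}$.
\end{proof}

\section{Path Sampling with Factor $1-\eps$}\label{sec:strong}
We keep the parameters of Section~\ref{sec:weak}, now with $\tau=1/b$. The new operation uses Proposition~\ref{prop:weak} to recover a fraction of an unknown gain without giving up the known value.

\begin{lemma}\label{lem:skip}
There is a constant $C'$, depending only on $\eps$ and $\delta$, with the following property. Let $\log b\le\ell\le\sqrt k$ and $T=b^\ell$. One can sample a set $S$ of columns, independently of the graph, with $\Pr[c\in S]\le T^{\delta-1}$. For any piece $e$ and fixed tables $x\le x'$, one can then compute a number $Z$ in $\poly(N)$ time from $x$ and the values of $x'$ on pieces anchored in $S$. W.h.p., with $\pi$ ranging over the $T$-decompositions of $e$,
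\[\max_\pi\Big(x(\pi)+\ell^{-C'}\sum_{e'\in\pi\cap\E_{\ell H}(e)}(x'(e')-x(e'))\Big)-\tau T\le Z\le\max_\pi x'(\pi).\]
\end{lemma}
\begin{proof}
Let $e=(u,v)$. The anchors of $\E_{\ell H}(e)$ belong to the set $\mathcal A$ of columns of order at least $\ord(e)-\ell H$ in the range of the anchor of $e$. This set depends only on that anchor, and $|\mathcal A|<2^{\ell H+1}$.

Build a graph on triples $(z,q,w)$. Here $z$ is $u$, $v$, or one of the first $2^{\ell H}$ vertices of $V(e)$, while $q\in[0\dd T]$ and $w\in[0,T]\cap\tau\mathbb Z$. The position of a triple is one plus the number of elements of $\mathcal A$ smaller than $\pos(z)$. For distinct $z\preceq z'$, add an ordinary edge from $(z,q,w)$ to $(z',q',w')$ if $(z,z')$ has a decomposition with $q'-q$ pieces and $x$-weight $w'-w$. These edges are found by dynamic programming. For each $e'=(z,z')\in\E_{\ell H}(e)$, add items from $(z,q,w)$ to $(z',q+1,w+x(e'))$. Their column is the rank of the anchor of $e'$ in $\mathcal A$. Since $H=O(\log b)$, this column graph has size at most $N'=T^{c}$ for a constant $c=c(\eps,\delta)$.

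For each attainable weight $W$, keep only the vertices on paths from $(u,0,0)$ to a vertex $(v,q,W)$. For each $\theta\in(0,1]\cap\tau\mathbb Z$, mark the items whose pieces have $x'-x\ge\theta$. Apply Proposition~\ref{prop:weak} with size $N'$, exponent $\delta/(2c)$, and additive error $\tau T$. Let $Z_{W,\theta}$ be the median of $\lceil\log^2N\rceil$ independent runs, and return $Z=\max(W+\theta Z_{W,\theta})$. Each run takes $T^{O(1)}=N^{o(1)}$ time.

All choices of $e,W,\theta$ use the same $\lceil\log^2N\rceil$ sampled subsets of $[1\dd N']$. Let $S$ be the union of their images in the sets $\mathcal A$ over all possible anchors of $e$. A column belongs to at most $\log N+1$ such sets $\mathcal A$. It is therefore in $S$ with probability $O(\log^3N\cdot T^{\delta/2}/(\tau T))\le T^{\delta-1}$.

Every path of the trimmed graph extends to a $T$-decomposition of $x$-weight $W$, which proves the upper bound. For the lower bound, fix $\pi$, take $W=x(\pi)$, and sort the gains $x'-x$ on $\pi\cap\E_{\ell H}(e)$ as $\theta_1\ge\theta_2\ge\cdots$. Unless all vanish, some $i$ has $i\theta_i\ge\sum_j\theta_j/(1+\ln T)$. The threshold $\theta_i$ gives a path with at least $i$ marked items. The total loss factor is $(1+\ln T)(\log N')^{O(1)}\le\ell^{C'}$, because $\log N'=O(\ell^2)$.
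\end{proof}

\subsection{Algorithm}
Let $R$ be a constant chosen below, and take $k$ to be a perfect $2^R$-th power. This changes $k$ by a factor $1-o(1)$, so $C$ and $C'$ do not depend on $R$. Put $\ell_0=1$, $\ell_1=k^{2^{-R}}$, and $\ell_{r+1}=\ell_r^2$ for $1\le r<R$. Thus $\ell_R=\sqrt k$. The \emph{blocks of rank $r$} partition the $k$ steps into consecutive groups of $\ell_r$.

We add further candidates to the maximum defining $x_{i,j}(e)$. For each $r\ge1$ such that $\ell=\ell_r$ divides $i$, apply Lemma~\ref{lem:skip} to $x=x_{i-\ell,j-\ell}$ and $x'=x_{i-\ell,j}$ with an independent sample $S_{i,r}$. The candidate is $Z/b^\ell$.

The output is still at most $\opt$ w.h.p., and the time is $\poly(N)$ since $b^J\le N$. A dependence on column $c$ is now a sequence of moves, each crossing some number $\ell$ of levels. A move either decreases the index by at least $\ell$ or needs a sampled anchor above $c$. The latter has probability at most $(\log N+1)b^{(\delta-1)\ell}$, independently across moves. There are at most $(2R+2)^k$ patterns of moves, so \eqref{eq:rate} holds with this number in place of $2^k$.

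\subsection{Analysis}
For the inner descendants $A'$ lying $\ell=\ell_r$ levels below a node $A$ whose height is a positive multiple of $\ell$, Lemma~\ref{lem:skip} gives
\begin{equation}\label{eq:skip}
x_j(A)\ge b^{-\ell}\sum_{A'}\big(r(A')x_j(A')+(1-r(A'))x_{j-\ell}(A')\big)-2\tau.
\end{equation}
Here $r(A')=\ell^{-C'}$ if $e(A')\in\E_{\ell H}(e(A))$, and $r(A')=0$ otherwise.

When the token enters a block of rank $r\ge1$, it now \emph{skips} it with probability $1/(4\ell_r)$, moving according to~\eqref{eq:skip}. Otherwise, it enters the sub-blocks of rank $r-1$ one by one. This rule does not depend on the leaf and takes convex combinations of valid inequalities, so \eqref{eq:survive} still holds.

Fix a typical leaf and its forced steps as in Section~\ref{sec:token}, using blocks of all ranks. If $r(A')=0$ for a block, then all of its steps are forced by Lemma~\ref{lem:tree}(c), and skipping it does not increase the lag. The outcome of a skip does not depend on the index. By the same coupling as before, we may therefore assume that a skip keeps the lag with probability $\ell^{-C'}$ and otherwise increases it by $\ell$. In particular, the lag grows by at most $\ell$ in any block of length $\ell$.

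\begin{lemma}\label{lem:lag}
If $R$ is large enough in terms of $C,C',\delta$, then the final lag is at most $2\delta k$ with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Put $\kappa=1/(10C'+21)$, $\eta_0=0$, and $\eta_r=1/\ell_r$ for $r\ge1$. By induction on $r$, we construct an integer $d_r=o(\ell_r)$ and numbers $\beta(B,a)\ge0$ for the blocks $B$ of rank $r$ such that:
\begin{enumerate}[label=(\roman*)]
\item a token that enters $B$ with lag at most $a$ leaves it with lag at most $a+d_r$ with probability at least $\exp(-\eta_r-\beta(B,a))$;
\item $\sum_{B,a}\beta(B,a)\le(1-\kappa)^rCk\ln k$.
\end{enumerate}
For $r=0$, take $d_0=0$ and use~\eqref{eq:budget}.

\emph{Passing many blocks.} Assume (i) for rank $r$. Consider consecutive blocks $B_0,\dots,B_{q-1}$ of this rank with $q\eta_r\le1$, and an integer $m\ge1$. Define
\[W(a)=\frac1{m\ell_r}\sum_{a'=0}^{m\ell_r-1}\sum_{s=0}^{q-1}\beta(B_s,a+a'+sd_r).\]
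We claim that a token entering $B_0$ with lag at most $a$ leaves $B_{q-1}$ with lag at most $a+m\ell_r+qd_r$ with probability at least
\begin{equation}\label{eq:lanes}
1-\exp\big(-m\exp(-1-W(a))\big).
\end{equation}
For an offset $o\in[0\dd\ell_r)$, put $a_i=a+o+i\ell_r$ and $w_i=\sum_s\beta(B_s,a_i+sd_r)$. Choose $o$ so that $w_0,\dots,w_{m-1}$ have average at most $W(a)$. We assign the token a \emph{lane} $i$, initially $0$, such that it enters $B_s$ with lag at most $a_i+sd_r$. It keeps its lane if the event in (i) occurs for this bound, and otherwise moves to lane $i+1$. Whenever it reaches lane $i$, it stays there to the end with conditional probability at least $\exp(-1-w_i)$. So it reaches lane $m$ with probability at most $\prod_{i<m}(1-\exp(-1-w_i))$. Convexity gives~\eqref{eq:lanes}.

\emph{Inductive step.} Let $B$ have length $\ell=\ell_{r+1}$. It has $q\ge\sqrt\ell$ sub-blocks, and $q\eta_r\le1$. Take $m=\lceil\ell^{1/4}\rceil$ and $d_{r+1}=m\ell_r+qd_r=o(\ell)$. The probability $p$ in (i) is at least $1-\frac1{4\ell}$ times~\eqref{eq:lanes}.

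If $W(a)\le\frac18\ln\ell$, then $p\ge\exp(-1/\ell)$, and we set $\beta(B,a)=0$. Otherwise,
\[p\ge\tfrac14\min\big(1,\ell^{1/4}\exp(-1-W(a))\big)\ge\ell^{1/10}\exp(-W(a)).\]
Skipping $B$ also gives $p\ge\ell^{-C'-2}$. We may thus set
\[\beta(B,a)=\min\big(W(a)-\tfrac1{10}\ln\ell,\ (C'+2)\ln\ell\big)\le(1-\kappa)W(a),\]
where the inequality follows by averaging the two arguments with weights $1-\kappa$ and $\kappa$. Since $\sum_aW(a)\le\sum_{s,a}\beta(B_s,a)$, property (ii) follows.

\emph{Conclusion.} Apply \eqref{eq:lanes} to all $q=\sqrt k$ blocks of rank $R$, with $a=0$ and $m=\lfloor\delta\sqrt k\rfloor$. By (ii), $W(0)\le\frac14\ln k$ for a large constant $R$. With probability $1-o(1)$, the final lag is at most $\delta k+o(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
If $\opt\ge t$, then \eqref{eq:survive} and Lemma~\ref{lem:lag} show that the output is at least $(1-2\eps-o(1))t$ w.h.p. Combine the targets as described at the start of Section~\ref{sec:weak}.
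\end{proof}

\section{Choosing the Starting Positions Online}\label{sec:probe}
We return to strings. For an interval $I$ of positions in $X$, put $f_I(l,r)=\LCS(X[I],Y[l\dd r))$. We pad $Y$ to length $n$ with a symbol absent from $X$.

\begin{definition}
For $\alpha\ge1$ and $v>0$, an answer to the \emph{$\alpha$-probe} $(I,y,v)$ is a value $y'\in[y+1\dd n]\cup\{\infty\}$ such that $f_I(y,y')\ge v$ if $y'<\infty$, and $y'\le r$ whenever $f_I(y,r)\ge\alpha v$.
\end{definition}

\begin{lemma}\label{lem:probe}
For all constants $\eps<1/10$ and $\delta,\gamma\in(0,1)$, there is a constant $D$ with the following property. Let $g=\Theta(n^\gamma)$ be a perfect $D$-th power, and let $I$ be the concatenation of $I_0,\dots,I_{g-1}$. Given any fixed oracle for $\alpha$-probes on these intervals, an $\frac\alpha{1-10\eps}$-probe on $I$ can be answered w.h.p.\ in $\poly(g)$ time and space. Moreover:
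\begin{enumerate}[label=(\alph*)]
\item the probes made on $I_c$ are determined by the random bits and the answers on $I_0,\dots,I_{c-1}$;
\item their number is at most $\Lambda_c$, where $\Lambda_c\le\poly(g)$ depends only on the random bits and $\mathbb E\Lambda_c=O(g^\delta)$.
\end{enumerate}
\end{lemma}

\subsection{Algorithm}
\paragraph{Fixing the Parameters.}
Let $(I,y,v)$ be the probe. Put $K=\lceil g^{\delta/4}\rceil$ and $c_0=\lceil5/(\gamma\delta)\rceil$, so that $K^{c_0}>n$. Set
\[R=\lceil c_0/\eps\rceil,\qquad D=\lceil4R/\delta\rceil,\qquad a=g^{1/D},\qquad\eta=\eps/D,\qquad s_0=\frac v{1-10\eps}.\]

\paragraph{Tasks.}
Build a complete $a$-ary tree of depth $D$ with leaves $I_0,\dots,I_{g-1}$. A \emph{task} $\nu$ consists of a node and a \emph{scale} for each node on the path from the root to it. We write $s(\nu)$ for the last scale; it is a guess of the node's contribution. The root task has scale $s_0$. A task of scale $s$ has one child task for each child node and each scale $s'=s/2^i\ge\eta s/a$, $i\ge0$. The \emph{slot} of a child task is the rank of its node among the $a$ child nodes.

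\paragraph{Rounds.}
For rounds $r=1,\dots,R$, we define \emph{starting positions} $P_r(\nu)$ for leaf tasks, and offers $\Of_r(\nu)$ and \emph{contexts} $C_r(\nu)$ for all tasks. Only a small part of these objects will be computed. Initially, $P_1(\nu)=\{0,K^{c_0}\}$. A \emph{gap} is an interval $[p\dd p')$ between consecutive starting positions.
\begin{enumerate}
\item \emph{Offers at leaves.} For a leaf task $\nu$ at $I_c$, make the probes $(I_c,p,v')$ for all $p\in P_r(\nu)$ with $p<n$ and all positive multiples $v'\le s(\nu)$ of $\eta s(\nu)$. Each finite answer $p'$ puts an offer $[p,p']$ of value $v'$ into $\Of_r(\nu)$.
\item \emph{Offers at other tasks.} Apply Corollary~\ref{cor:chain} to the lists $\Of_r(\nu')$ of the child tasks, with $s=s(\nu)$, error $\eta$, and exponent $\delta/(4D)$. Use an independent sample for each pair $(\nu,r)$. Cap the resulting values at $s(\nu)$ to get $\Of_r(\nu)$.
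\item \emph{Contexts.} The root has the single context $y$. For a task $\nu$, let $F_i(z,z')$ be the largest value of a chain within $[z,z']$ formed from the lists $\Of_r$ of \emph{all} child tasks in slots before $i$. For a child task $\nu'$ in slot $i$, the set $C_r(\nu')$ consists of the thresholds
\[\min\{z'\ge z:F_i(z,z')\ge j\eta s(\nu')\},\qquad z\in C_r(\nu),\quad j\in\mathbb Z,\quad0\le j\le\frac{s(\nu)}{\eta s(\nu')},\]
whenever they exist.
\item \emph{Refinement.} For a leaf task, obtain $P_{r+1}(\nu)$ from $P_r(\nu)$ by splitting into $K$ equal parts every gap of length greater than one that contains a context in $C_r(\nu)$.
\end{enumerate}
Consider the root's offers, over all rounds, that start at or after $y$ and have value at least $v$. The answer is their smallest right endpoint, or $\infty$ if there are none.

\subsection{Correctness}
The inputs of Corollary~\ref{cor:chain} at $(\nu,r)$ depend only on the oracle, the samples of earlier rounds, and the samples of round $r$ strictly below $\nu$. They are thus independent of the sample of $(\nu,r)$. So all applications succeed w.h.p., which we assume. By induction, an offer $[l,l']$ of a task at node $A$ has value at most $f_A(l,l')$. Hence a finite answer $y'$ satisfies $f_I(y,y')\ge v$.

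Suppose now that $f_I(y,y^*)\ge\alpha s_0$. Choose cuts $y=l_0\le\dots\le l_g=y^*$ and \emph{masses} $0\le m_c\le f_{I_c}(l_c,l_{c+1})/\alpha$ with $\sum_cm_c=s_0$. For a node $A$, let $m(A)$ be its total mass, and let $l(A)$ and $l'(A)$ be the cuts at its two ends. A task is \emph{matched} if every node $A$ on its root path has a scale $s$ with $s/2<m(A)\le s$. Each node has at most one matched task. A child node of a matched task of scale $s$ has one unless its mass is below $\eta s/a$.

A matched leaf task at $I_c$ is \emph{refined} in round $r$ if its gap containing $l_c$ is split in that round. Let $u_r(A)$ be the total mass of such leaves below $A$.

\begin{lemma}\label{lem:context}
Let $\nu$ be a matched task at a node $A$ of height $h$, and let $z\in C_r(\nu)$ satisfy $z\le l(A)$. The largest value of an offer of $\Of_r(\nu)$ within $[z,l'(A)]$, or $0$ if there is none, is at least
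\[(1-(7h+2)\eta)\,m(A)-u_r(A).\]
\end{lemma}
\begin{proof}
Write $s=s(\nu)<2m(A)$. First let $A=I_c$. If some $p\in P_r(\nu)$ lies in $[z\dd l_c]$, round $m_c$ down to a multiple $v'$ of $\eta s$. The answer to $(I_c,p,v')$ is at most $l_{c+1}$, and $v'\ge(1-2\eta)m_c$. If there is no such $p$, then $z$ and $l_c$ lie in the same gap, whose length exceeds one. Then $\nu$ is refined and the bound is nonpositive.

Now let $A$ have children $A_0,\dots,A_{a-1}$, and put $l(A_a)=l'(A)$ and $\Phi_i=F_i(z,l(A_i))$. The sequence $\Phi_i$ is nondecreasing. Suppose that $\Phi_a<s$ and that $A_i$ has a matched task $\nu'$, of scale $s'$. The threshold $z'$ for $j=\lfloor\Phi_i/(\eta s')\rfloor$ belongs to $C_r(\nu')$, and $z'\le l(A_i)$. Append the offer provided by induction for $(\nu',z')$ to a best chain within $[z,z']$. Since $s'<2m(A_i)$, we obtain
\[\Phi_{i+1}\ge\Phi_i+(1-(7h-3)\eta)\,m(A_i)-u_r(A_i).\]
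The children without matched tasks have total mass at most $\eta s<2\eta m(A)$. Summing gives
\[\Phi_a\ge(1-(7h-1)\eta)\,m(A)-u_r(A),\]
which is also true if $\Phi_a\ge s$. Corollary~\ref{cor:chain} lowers this bound by at most $\eta m(A)+\eta s\le3\eta m(A)$. Capping at $s\ge m(A)$ preserves it.
\end{proof}

Gap lengths are powers of $K$, so each leaf task is refined in at most $c_0$ rounds. Some round therefore has $u_r(I)\le c_0s_0/R\le\eps s_0$. By Lemma~\ref{lem:context}, the root has an offer within $[y,y^*]$ in that round with value at least $(1-10\eps)s_0=v$. The answer is thus at most $y^*$, as required.

\subsection{Online Evaluation and Load}
We compute $\Of_r(\nu)$ only if $\nu$ is \emph{$r$-live}. The root is $r$-live for all $r\le R$, and no task is $(R+1)$-live. A child $\nu'$ of $\nu$ is $r$-live if
\begin{itemize}
\item $\nu$ is $(r+1)$-live, or
\item $\nu$ is $r$-live and the sample of $(\nu,r)$ contains the list of $\nu'$.
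\end{itemize}
Liveness depends only on the random bits. By induction, an $r$-live task is also live in all earlier rounds, and its ancestors are $r$-live.

These lists suffice. An $r$-live internal task needs only the lists of its sampled children, which are $r$-live. An $r$-live leaf task at $I_c$ needs its contexts from rounds $r'<r$. They require the lists $\Of_{r'}$ of those children of its ancestors that lie in earlier slots. These children are $(r-1)$-live, hence $r'$-live, and they lie entirely before $I_c$. We can therefore process the intervals from left to right, computing the lists of a live task when its last interval ends. This proves part (a) of Lemma~\ref{lem:probe}.

For part (b), note that $|C_r(\nu')|\le|C_r(\nu)|\cdot2s(\nu)/(\eta s(\nu'))$. The ratios telescope, so a live leaf task $\nu$ makes
\begin{equation}\label{eq:size}
O(Ks_0/s(\nu))
\end{equation}
probes over all rounds. If $\nu$ is live, then one can label its root path with rounds, starting from $R$, so that each edge either decreases the round by one or is sampled in the current round. There are at most $2^D$ such labelings. An edge from scale $s$ to scale $s'$ is sampled with probability $O(g^{\delta/(4D)}s'/s)$, independently of the other edges on the path. Fewer than $R$ edges decrease the round, and for these we use $1\le(a/\eta)s'/s$. Since $a^R\le g^{\delta/4}$,
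\begin{equation}\label{eq:live}
\Pr[\nu\text{ is live}]=O(g^{\delta/2}s(\nu)/s_0).
\end{equation}
Let $\Lambda_c$ be the sum of the bounds \eqref{eq:size} over the live tasks at $I_c$. There are $O(\log^Dn)$ tasks at $I_c$, so $\mathbb E\Lambda_c=O(g^{3\delta/4}\log^Dn)=O(g^\delta)$.

Finally, $s_0/s(\nu)\le(a/\eta)^D=O(g)$. Hence $\Lambda_c$ and the total number of leaf offers are $\poly(g)$. By Corollary~\ref{cor:chain}, all endpoints of all lists belong to $U(\Of)$, where $\Of$ is the set of leaf offers. So every list has size $\poly(g)$, with an exponent independent of $D$. The thresholds are computed by dynamic programming over these lists. This completes the proof of Lemma~\ref{lem:probe}.

\section{The Full Algorithm}\label{sec:full}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d$ be an integer constant chosen below. Apply Lemma~\ref{lem:probe} with $\gamma=1/d$, exponent $\delta/2$, and error $\eps/(20d)$. Let $g$ be the least perfect $D$-th power with $g\ge n^\gamma$. Pad $X$ to length $g^d=O(n)$ with a symbol absent from $Y$, and consider the complete $g$-ary tree over its positions.

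At a leaf $i$, we answer a probe $(\{i\},y,v)$ by $\nxt_Y(X[i],y)$ if $v\le1$, and by $\infty$ otherwise. This is a correct answer with $\alpha=1$. At an internal node, we use Lemma~\ref{lem:probe} with fresh random bits for each probe. By part (a) of that lemma, all probes on a node are known when the stream reaches its first position. They run side by side and are discarded when the node ends.

For correctness, imagine that every probe draws in advance the bits of all sub-probes that it could make. There are polynomially many of them, and their answers form an oracle independent of its own samples. The depth is constant, so all answers are correct w.h.p. At the root, $\alpha=(1-\frac\eps{2d})^{-d}\le(1-\frac\eps2)^{-1}$. We start the root probes with $y=0$ and all values $v=(1-\frac\eps2)^{-i}/\alpha\le n$, $i\ge0$. The largest $v$ with a finite answer, or $0$ if there is none, lies between $(1-\eps)\LCS(X,Y)$ and $\LCS(X,Y)$.

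To bound the memory, fix a position of the stream, and let $N_i$ be the number of probes on its ancestor at depth $i$. Then $N_0=O(\log n)$. The probes on this ancestor are determined before their own bits are drawn. Given these probes, part (b) of Lemma~\ref{lem:probe} bounds $N_{i+1}$ by a sum of $N_i$ independent variables, each at most $\poly(g)$ and of mean $O(g^{\delta/2})$. By \eqref{eq:chernoff}, w.h.p.,
\[N_{i+1}\le O(g^{\delta/2})N_i+\poly(g).\]
Hence $O(n^{\delta/2})\poly(g)$ probes are open at any time; we abort if this bound is exceeded. Each open probe uses $\poly(g)$ space and $\poly(g)$ time per symbol. These exponents are absolute, so a sufficiently large $d=O(1/\delta)$ makes both totals $O(n^\delta)$.

To report after a prefix $X'$, copy the state and finish the open probes, answering $\infty$ to every probe on a later interval. These answers are correct for $X'$ followed by padding, so the same analysis applies to the report. It takes $O(n^\delta)$ time.
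\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (a), let $Y$ list the possible values in increasing order and rescale $\delta$; the oracle is a comparison. For (b), implement the oracle by scanning $Y$. For (c), use binary search in the occurrence lists of $Y$.

For (d), store both strings and their occurrence lists in balanced search trees, so that edits and oracle calls take polylogarithmic time. Run the algorithm with error $\eps/3$, streaming the shorter string, to get $Z$. Report $(1-\eps/3)Z$ now and for the next $\lfloor\eps Z/3\rfloor$ edits, and then recompute. This is correct because an edit changes the LCS length by at most one.
\end{proof}

\appendix
\section{Proof of Corollary~\ref{cor:chain}}\label{app:chain}
Number the slots from $1$, and assume $\eta<1$. Define the bounded quantities
\[d=\lceil\log_gn\rceil,\quad\xi=\frac\eta{2d},\quad\kappa=\lceil4/\xi\rceil,\quad m_0=1,\quad m_h=2\kappa(m_{h-1}+1)+1,\quad\zeta=\frac\xi{2(m_d+3)}.\]
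A \emph{box} is an interval of slots together with an interval of positions. A \emph{certificate} is a box with a positive value. It is \emph{valid} if the box contains a chain of offers of at least that value. Certificates form a chain if their slot intervals are disjoint and increasing and each position interval ends no later than the next begins. The offers are the certificates of level $0$.

\paragraph{Construction.}
Consider a level $h\in[1\dd d]$ and a scale $\sigma=2^is$, $i\in\mathbb Z$, in $[\eta s/(8a),as]$. Put $u=\zeta\sigma/a$. For each window of level $h$ and each box $B$ whose position endpoints are grid points of that window, build the following column graph.

Its main vertices are the pairs of a slot boundary and a grid point within $B$, with ordinary edges that advance either coordinate. Its columns are the pairs (slot, $j$) with $1\le j\le2\sigma/u$, in lexicographic order. For each grid sub-box $B'$ and each $w\in[1\dd\lfloor2\sigma/u\rfloor]$, add a path of $w$ items from the first corner of $B'$ to the last. Its $j$-th item has column $(c,j)$, where $c$ is the anchor of the slot interval of $B'$. Mark all these items if $B'$ contains a chain of certificates of levels below $h$ with total value at least $wu$ and individual values at least $\zeta wu$.

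The graph has size $N=\poly(g)$, and we may take $N\ge g$. Apply Theorem~\ref{thm:path} with error $\zeta$, with $t=a=\zeta\sigma/u$, and with a small exponent $\delta'$. Use one independent sample for each pair $(h,\sigma)$. If the result $Z$ is positive, create a certificate of level $h$ and scale $\sigma$, with box $B$ and value $\min(Zu,2\sigma)$. The marks depend only on samples of lower levels. By induction, all certificates are valid w.h.p.

Let $Z(l,r)$ be the largest value of a chain of certificates within $[l,r]$ whose individual values are at least $\zeta s$. Then $Z(l,r)\le F(l,r)$.

\paragraph{Accuracy.}
Discard the offers of value below $\eta s/(2a)$ from an optimal chain, losing at most $\eta s/2$. We claim that a chain of the remaining offers within a window of level $h$ can be replaced by a chain of at most $m_h$ certificates of level at most $h$. These certificates lie within its bounding box and retain at least a $(1-\xi)^h$ fraction of its value.

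For $h=0$, the chain has at most one offer. For $h\ge1$, group its offers by the half-open grid cell containing their left endpoint. A group without its last offer lies in a window of level $h-1$. By induction, each group can be replaced by at most $m_{h-1}+1$ certificates. Delete every $\kappa$-th group, choosing the residue class of smallest value. This loses at most a $\xi/4$ fraction. The upper grid point of a deleted group's cell separates all earlier groups from all later ones.

The remaining groups form runs of fewer than $\kappa$ groups. Keep the certificates of the first and last nonempty runs. The other runs, if any, lie in a chain of grid boxes. The bounding box $B$ of these grid boxes lies between the two kept runs. Let $v_1,\dots,v_p$ be the values of these middle runs, where $p\le a$, and let $V=\sum v_i$. Since $\eta s/(4a)\le V\le as$, there is a scale with $\sigma\le V<2\sigma$.

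In run $i$, the certificates of value below $\zeta v_i$ sum to at most $m_d\zeta v_i$. So the path with $\lfloor(1-m_d\zeta)v_i/u\rfloor$ items through its box is marked. The certificate for $B$ at scale $\sigma$ therefore has value at least
\[(1-\zeta)\big((1-m_d\zeta)V-au\big)-au\ge(1-(m_d+3)\zeta)V=(1-\xi/2)V.\]
This proves the claim. Applying it with $h=d$ and dropping certificates of value below $\zeta s$ gives $Z(l,r)\ge(1-\eta)F(l,r)-\eta s$.

\paragraph{Sampling.}
A list of scale $s'$ in slot $c$ can affect $Z$ only if $s'\ge\zeta s$, or if there is a sequence $(h_1,\sigma_1),\dots,(h_p,\sigma_p)$ with the following properties. The levels decrease and $2\sigma_1\ge\zeta s$. Moreover, with $\sigma_{p+1}=s'$, the sample of each $(h_i,\sigma_i)$ contains a column $(c',j)$ such that $c'$ is an anchor above $c$ and $\zeta ju_i\le2\sigma_{i+1}$, where $u_i=\zeta\sigma_i/a$. We sample exactly the lists that meet one of these two conditions.

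The requirement on the sample of $(h_i,\sigma_i)$ holds with probability $O(N^{\delta'}\log n\cdot\sigma_{i+1}/\sigma_i)$, independently for different $i$. The product telescopes, and there are $O(\log^dn)$ sequences. For a small constant $\delta'$, the list is thus sampled with probability $O(g^\delta s'/s)$. This bound is trivial if $s'\ge\zeta s$.

\paragraph{Running Time.}
Run the construction with the unsampled lists emptied, which does not change $Z$. We may assume that the algorithm of Theorem~\ref{thm:path} returns $0$ whenever it sees no marked item. Indeed, such a run is also a run on the unmarked graph, where it returns $0$ w.h.p. Every certificate then contains an offer of $\Of$. So only windows containing such an offer need to be processed, and all position endpoints lie in $U(\Of)$. Each level has $\poly(g,|\Of|)$ certificates, and marks are computed by dynamic programming.

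Let $\Of'$ contain the offer $[l,r]$ with value $Z(l,r)$ for all $l<r\le n$ in $U(\Of)$ with $Z(l,r)>0$. Properties (a) and (b) follow from the bounds on $Z$. Each offer of $\Of'$ contains an offer of $\Of$, so $U(\Of')\subseteq U(\Of)$. \qed

\end{document}
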